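# The Carlsson–Mellit vanishing conjecture and unimodality of $\nabla^k s_\lambda$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Carlsson and Mellit conjectured that each irreducible representation of $S_n$ occurs in a single homological degree of the Tor groups of the equivariant homology of the positive unramified affine Springer fibre. They made a stronger conjecture for open Hessenberg varieties. We prove both conjectures. We also show that the derived McKay correspondence for $\mathrm{Hilb}^n(\mathbb C^2)$ sends each simple module supported at the origin to a shifted Cohen–Macaulay sheaf. It follows that $\nabla^k s_\lambda$ is, up to sign, the character of a representation of $GL_2\times S_n$. In particular its Schur coefficients are $q,t$-unimodal, and are parity-unimodal at $t=1/q$.

## 1. Introduction

Fix $n\ge2$, and put $A=\mathbb C[x_1,\dots,x_n]$ and $R=A[y_1,\dots,y_n]$. For $\lambda\vdash n$, let $S^\lambda$ be the Specht module and write $M_\lambda=\mathrm{Hom}_{S_n}(S^\lambda,M)$. Let $d(\lambda)$ be the number of diagonal boxes of $\lambda$, and let
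$$\iota(\lambda)=\sum_{j\le d(\lambda)}(\lambda'_j-j)$$
be the number of boxes below the diagonal. Then
$$\iota(\lambda)+\iota(\lambda')+d(\lambda)=n.\tag{1}$$

### The problem

Let $\gamma$ be a diagonal $n\times n$ matrix with distinct nonzero entries, and let $T\subset GL_n$ be the diagonal torus. For $k\ge1$, the *positive affine Springer fibre* $Z_k$ parametrizes the complete lattice chains
$$\mathbb C[[z]]^n\supseteq L_0\supset L_1\supset\dots\supset L_n=zL_0,\qquad z^k\gamma L_j\subseteq L_j .$$
Its equivariant Borel–Moore homology $M_k=H^T_*(Z_k)$ is an $R$-module. The $x_i$ are the equivariant parameters, and $y_i$ multiplies the $i$-th coordinate by $z$. There are two commuting actions of $S_n$. The *dot* action permutes the variables, and the *star* (Springer) action is $R$-linear. Subscripts $\lambda$ refer to the dot action.

Let $h:[n]\to[n]$ be nondecreasing with $h(i)\ge i$. The Hessenberg variety
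$$\mathrm{Hess}_h=\{F_\bullet\in \mathrm{Fl}(\mathbb C^n):\gamma F_i\subseteq F_{h(i)}\text{ for all }i\}$$
is smooth and projective. For $1\le l\le h(1)$, let $U_{h,l}\subseteq\mathrm{Hess}_h$ be the open set where $F_l$ lies in no coordinate hyperplane. The pairs $(h,l)$ encode the partial Dyck paths of [CM].

Carlsson and Mellit [CM, Conjectures A and A′] conjectured that $S^\lambda$ occurs in $\mathrm{Tor}^R_i(M_k,\mathbb C)$, and in $\mathrm{Tor}^A_i(H_T^*(U_{h,l}),\mathbb C)$, only for $i=\iota(\lambda)$.

### Previous results

The motivation is a conjecture of Bergeron, Garsia, Haiman and Tesler [BGHT]: the Schur coefficients of $(-1)^{\iota(\lambda)}\nabla^k s_{\lambda'}$ lie in $\mathbb N[q,t]$. Here $\nabla$ multiplies the modified Macdonald polynomial $\tilde H_\mu$ by $q^{n(\mu')}t^{n(\mu)}$.

- Haiman [H2] realized $\nabla^k e_n$ as a character of $GL_2\times S_n$, using the Hilbert scheme. Bergeron [Be] proposed conjectural modules for hook shapes.
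- Blasiak, Haiman, Morse, Pun and Seelinger [BHMPS] proved the Loehr–Warrington formula. Together with Schur positivity of LLT polynomials, this gives positivity in $\mathbb N[q,t]$ for all $\lambda$.
- Carlsson and Mellit [CM] computed the character of $M_k$. They showed that A′ implies A and that A implies positivity, and they tested both conjectures by computer.
- Boixeda Alvarez and Losev [BL] related this homology to the Procesi bundle, extending work of Kivinen [Ki].
- The character formula of [CM] was recently extended to rational slopes [BHM, KO].

These character formulas determine only the Euler characteristic of Tor, so they do not exclude cancellation. To my knowledge, Conjectures A and A′ have remained open, and so has $GL_2$-positivity for general $\lambda$.

### New results

**Theorem 1.** *Conjectures A and A′ hold. That is, for all $k\geq 1$, all $(h,l)$, all $\lambda\vdash n$ and all $i\ne\iota(\lambda)$,*
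$$\mathrm{Tor}_i^R(M_k,\mathbb C)_\lambda=0\qquad\text{and}\qquad \mathrm{Tor}_i^A(H_T^*(U_{h,l}),\mathbb C)_\lambda=0 .$$

By [CM, §6.4], the second statement says that $H^j(U_{h,l})_\lambda$ is pure of weight $j+\iota(\lambda)$.

Let $H=\mathrm{Hilb}^n(\mathbb C^2)$, let $\mathcal P$ be the Procesi bundle, and let $\mathcal K$ be the Koszul complex of $x_1,y_1,\dots,x_n,y_n$ on $\mathcal P$. Its summand $\mathcal K_\lambda$ is the image of the simple module $S^\lambda$ under the derived McKay equivalence $(\mathcal P\otimes^{L}_R-)^{S_n}$.

**Theorem 2.** *The complex $\mathcal K_\lambda$ has exactly one nonzero homology sheaf $\mathcal F_\lambda$, in degree $\iota(\lambda)$. This sheaf is Cohen–Macaulay of dimension $n-d(\lambda)$, and*
$$\mathcal Ext^{\,n+d(\lambda)}(\mathcal F_{\lambda'},\mathcal O_H)\cong\mathcal F_{\lambda}(-1).$$

**Theorem 3.** *For $k\ge1$, the space $\mathrm{Tor}^R_{\iota(\lambda)}(M_k,\mathbb C)_\lambda$, with the star action twisted by sign, is a polynomial representation of $GL_2\times S_n$ with character $(-1)^{\iota(\lambda)}\nabla^ks_{\lambda'}$.*

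*Hence each Schur coefficient $c(q,t)$ of this function is a nonnegative integer combination of the polynomials $(qt)^a(q^b+q^{b-1}t+\dots+t^b)$. Every homogeneous component of $c$ is symmetric and unimodal. The even-degree and odd-degree coefficients of $c(q,q^{-1})$ are separately unimodal.*

### Method

Stucky [St] proves parity-unimodality of the rational $q$-Schröder polynomials in two steps. He expresses them as isotypic Euler characteristics of a Koszul complex that has a single homology group. He then uses an $\mathfrak{sl}_2$-action on that group which commutes with the symmetric group.

Our vanishing theorem resembles his first step, and Section 8 uses the idea of his second. Our Koszul complex is not a resolution, but we show that each isotypic component has a single homology group, in a degree depending on the component.

Sections 3–5 prove vanishing *below* degree $\iota(\lambda)$. Sections 6–7 transfer this to the Hilbert scheme. There the Koszul complex is self-dual, and identity (1) turns the lower bound for $\lambda'$ into the upper bound for $\lambda$.

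## 2. Preliminaries

Put $\Delta=\prod_{i<j}(x_i-x_j)$. Let $\mathcal N$ be the subring of $\mathbb C(x)[y^{\pm1}]\rtimes S_n$ generated by $A$, the $y_i^{\pm1}$, the group $S_n$, and the elements
$$\partial_{ij}=(x_i-x_j)^{-1}\big(1-(ij)\big).$$
This is the extended affine nil-Hecke ring of Kostant and Kumar. It is a free left $A$-module. We use the following results from [CM, Theorem A and §6].

**(CM1)** $M_k=\mathcal N\cap\Delta^{-k}(R\rtimes S_n)$. The ring $R$ and the dot action act by left multiplication. The star action is right multiplication.

**(CM2)** Let $q,t$ record degree in $x,y$, and let the alphabets $X,Y$ record the star and dot actions. The Frobenius character of $M_k$ is
$$q^{-k\binom n2}\,\omega_X\nabla_X^k\, e_n\!\left[\frac{XY}{(1-q)(1-t)}\right].$$

**(CM3)** Let $\bar L_0$ be the image of $L_0$ in $\mathbb C^n$ modulo $z$. Let $U_k\subset Z_k$ be the open set where $\bar L_0$ lies in no coordinate hyperplane. Then $y_1,\dots,y_n$ is a regular sequence on $M_k$, and restriction gives $M_k/(y)M_k\cong H_*^T(U_k)$. Thus
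$$\mathrm{Tor}^R_i(M_k,\mathbb C)=\mathrm{Tor}^A_i(H_*^T(U_k),\mathbb C).\tag{2}$$

**Monodromy.** The modules $M_k$, $H^T_*(U_k)$ and $H_T^*(U_{h,l})$ do not depend on $\gamma$, and their dot action is the monodromy action [CM]. We may therefore take $\gamma$ general.

Each auxiliary $T$-variety below is the fibre at $\gamma$ of a $(T\rtimes S_n)$-equivariant family over the regular diagonal matrices. Only finitely many families occur in any one argument. Over some $S_n$-stable dense open set $\Omega$, their equivariant homology groups form local systems. So $\Gamma=\pi_1(\Omega/S_n)$ acts on these groups, compatibly with maps of families. The action is semilinear over $A$ through the surjection $\Gamma\to S_n$.

For a graded $A$-module $M$ with such an action, consider the condition

> **(L)** For every $\lambda$ and every $i<\iota(\lambda)$, the representation $S^\lambda$ is not a $\Gamma$-composition factor of $\mathrm{Tor}_i^A(M,\mathbb C)$.

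Condition (L) is preserved by extensions and direct sums.

## 3. Syzygies of Garsia–Procesi rings

Let $\kappa\vdash n$ have $l$ parts. Let $A_\kappa$ be the cohomology ring of the Springer fibre of a nilpotent matrix of Jordan type $\kappa$. We use these classical facts [DP, GP, BG].

- The Chern classes of the tautological line bundles give a surjection $A\to A_\kappa$ with $S_n$-stable kernel, and $\dim A_\kappa=n!/\prod\kappa_a!$.
- Let $x_i$ act on $\mathbb C[\xi_1,\dots,\xi_n]$ as $\partial/\partial\xi_i$. Then $A_\kappa^*$ is the submodule generated by the Specht polynomials of shape $\kappa$. These are the products of the Vandermonde determinants of the columns of a tableau.

**Proposition 4.** *$A_\kappa$ satisfies (L).*

*Proof.* **Step 1: a model for $A_\kappa^*$.** Let $W$ have basis $w_1,\dots,w_l$. Let $B\subset GL(W)$ be the upper triangular group and $\mathfrak n$ the space of strictly upper triangular matrices. For every finite-dimensional $GL(W)$-module $E$,
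$$H^{>0}(B,\mathbb C[\mathfrak n]\otimes E\otimes\mathbb C_{-\kappa})=0.\tag{3}$$
This is the vanishing of higher cohomology for dominant line bundles on the cotangent bundle of the flag variety [Br]. By Kostant's multiplicity formula, $H^0$ then has the dimension of the $\kappa$-weight space of $E$.

Put
$$K=(\mathbb C[\mathfrak n]\otimes W^{\otimes n}\otimes\mathbb C_{-\kappa})^B,$$
so that $\dim K=n!/\prod\kappa_a!$. View elements of $K$ as polynomial maps $f:\mathfrak n\to W^{\otimes n}$. Let $S_n$ permute the tensor factors, and define $(x_if)(e)$ by applying $e$ to the $i$-th factor of $f(e)$.

Identify $w_a$ with $\xi^{a-1}$. Evaluation at $e=d/d\xi$ is an $A\rtimes S_n$-linear map $K\to\mathbb C[\xi_1,\dots,\xi_n]$. It sends the highest weight vector $\bigotimes_j(w_1\wedge\dots\wedge w_{\kappa'_j})$, viewed as a constant map, to a Specht polynomial. So its image contains $A_\kappa^*$. Comparing dimensions gives $K\cong A_\kappa^*$.

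**Step 2: an upper bound for $K$.** Let $S_{\mathbf a}=S_{a_1}\times\dots\times S_{a_r}$ act on the first $m=\sum a_j\le n$ indices. We claim that
$$\mathrm{Tor}^A_j(K,\mathbb C)^{S_{\mathbf a}}=0\qquad\text{for } j>\tbinom{r+1}2+n-m.\tag{4}$$

Let $C$ be the complex $\mathbb C[\mathfrak n]\otimes W\xrightarrow{\,e\,}\mathbb C[\mathfrak n]\otimes W$ in homological degrees $1,0$. Take tensor powers over $\mathbb C[\mathfrak n]$, with the usual sign rule. The Koszul complex of $x_1,\dots,x_n$ on $K$ is $(C^{\otimes n}\otimes\mathbb C_{-\kappa})^B$, and
$$(C^{\otimes n})^{S_{\mathbf a}}=\mathrm{Sym}^{a_1}C\otimes\dots\otimes\mathrm{Sym}^{a_r}C\otimes C^{\otimes(n-m)}.$$

The product of the first $r$ factors is a summand of $\mathrm{Sym}(C^{\oplus r})$. The latter is the Koszul complex of the $lr$ equations defining
$$Z=\{(e,\varphi)\in\mathfrak n\times\mathrm{Hom}(W,\mathbb C^r):\varphi e=0\}.$$
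By depth sensitivity, its homology vanishes above degree $lr-\operatorname{codim}Z=\dim Z-\dim\mathfrak n$.

Stratify $Z$ by the Schubert cell containing $\ker\varphi$. Consider the $B$-orbit of $\langle w_a:a\notin J\rangle$, where $|J|=p\le r$, and put $c=\sum_{a\in J}(l-a)$. This cell has dimension $c-\binom p2$. For a fixed kernel, $\varphi$ depends on $rp$ parameters, and the condition $e(W)\subseteq\ker\varphi$ has codimension $c$ in $\mathfrak n$. Hence
$$\dim Z-\dim\mathfrak n\le\max_{p\le r}\Big(rp-\tbinom p2\Big)=\tbinom{r+1}2 .$$

The factor $C^{\otimes(n-m)}$ is a free complex of length $n-m$. So $(C^{\otimes n})^{S_{\mathbf a}}$ is exact above degree $\binom{r+1}2+n-m$. After twisting by $\mathbb C_{-\kappa}$, its terms are $B$-acyclic by (3). Taking $B$-invariants therefore preserves exactness in this range, which proves (4).

**Step 3: duality.** Koszul duality gives
$$\mathrm{Tor}^A_i(A_\kappa,\mathbb C)^*\cong\mathrm{Tor}^A_{n-i}(K,\mathbb C)\otimes\mathrm{sgn}.$$
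If $S^\lambda$ occurs on the left, then $S^{\lambda'}$ occurs in $\mathrm{Tor}^A_{n-i}(K,\mathbb C)$. Take $r=d(\lambda)$ and $a_j=\lambda'_j$. The module $S^{\lambda'}$ has nonzero $S_{\mathbf a}$-invariants, so (4) gives
$$i\ge\sum_{j\le r}\lambda'_j-\tbinom{r+1}2=\iota(\lambda).\qquad\square$$

## 4. The lower bound for open Hessenberg varieties

**Proposition 5.** *$H_T^*(U_{h,l})$ satisfies (L).*

We prove this by filtering the module by copies of the rings $A_\kappa$.

A subspace $F\subseteq\mathbb C^n$ lies in no coordinate hyperplane if and only if it generates $\mathbb C^n$ under $\gamma$. For such an $F$ of dimension $l$, define its *type* $\kappa$ by
$$\kappa'_1+\dots+\kappa'_j=\dim(F+\gamma F+\dots+\gamma^{j-1}F).$$
This is a partition of $n$ with $l$ parts. Let $Y_\kappa\subseteq U_{h,l}$ be the locus where $F_l$ has type $\kappa$. By semicontinuity of rank, these loci can be ordered so that initial unions are closed.

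Fix $\kappa$. Let $E$ have basis $e_{a,j}$ for $1\le a\le l$ and $0\le j<\kappa_a$, graded by $j$. Let $\nu$ be the nilpotent operator $e_{a,j}\mapsto e_{a,j+1}$, where $e_{a,\kappa_a}=0$. Put
$$D=\langle e_{1,0},\dots,e_{l,0}\rangle,\qquad \Sigma=\nu+\mathrm{Hom}(E,D)\subseteq \mathrm{End}\,E.$$
Brunovský's normal form [Bru] states that $F$ has type $\kappa$ if and only if some isomorphism $g:E\to\mathbb C^n$ satisfies $gD=F$ and $g^{-1}\gamma g\in\Sigma$.

Let $P\subseteq GL(E)$ be the stabilizer of $D$. For a given $F$, these isomorphisms $g$ form a torsor under
$$Q=\{g\in P:(g\nu-\nu g)E\subseteq D\}.$$
The group $Q$ is open in a vector space, so it is connected. Put
$$\Sigma_\gamma=\{\sigma\in\Sigma:\sigma\text{ is conjugate to }\gamma\},$$
$$\Phi=\{F_\bullet\in\mathrm{Fl}(E):F_l=D,\ \nu F_i\subseteq F_{h(i)}\text{ for all }i\}.$$

Because $h(i)\ge l$ for all $i$, replacing $\nu$ by any $\sigma\in\Sigma$ does not change $\Phi$. Therefore
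$$Y_\kappa=\{g:g^{-1}\gamma g\in\Sigma\}\times^Q\Phi.$$
The torus $T$ acts freely on the first factor, with quotient $\Sigma_\gamma$. So, up to a degree shift,
$$H^T_*(Y_\kappa)\cong H_*^Q(\Sigma_\gamma\times\Phi).\tag{5}$$
Under (5), the $x_i$ act as the Chern classes of the eigenline bundles on $\Sigma_\gamma$, up to a common sign. The identification holds in families, with $Q$ and $\Phi$ constant.

We need two observations. First, for every $\sigma\in\Sigma$,
$$[\mathrm{End}\,E,\sigma]+\mathrm{Hom}(E,D)=\mathrm{End}\,E.\tag{6}$$
Indeed, an operator trace-orthogonal to the left side commutes with $\sigma$ and kills $D$. It is zero because $D$ generates $E$ under $\sigma$.

Second, put $\rho(c)e_{a,j}=c^je_{a,j}$, and let $c\in\mathbb C^*$ act by
$$\sigma\mapsto c\,\rho(c)^{-1}\sigma\rho(c),\qquad F_\bullet\mapsto\rho(c)^{-1}F_\bullet.\tag{7}$$
An operator of degree $j$ has weight $1-j$. So this action contracts $\Sigma$ to $\nu$ as $c\to0$.

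**Lemma 6.** *$\Sigma_\gamma$ is smooth, and $H^*(\Sigma_\gamma)\cong A_\kappa$ compatibly with $A$ and $\Gamma$.*

*Proof.* This is the usual argument for Slodowy slices. Let $\widetilde\Sigma$ consist of the pairs of an element $\sigma\in\Sigma$ and a complete $\sigma$-stable flag. By (6), $\Sigma$ is transverse to conjugacy classes. Hence the ordered eigenvalue map $\widetilde\Sigma\to\mathbb C^n$ is smooth. Restrict it to the line through $\gamma$.

The action (7) covers the scaling of this line. It contracts the total space onto the Springer fibre of $\nu$, which is projective. The total space therefore has cohomology $A_\kappa$.

For a smooth $\mathbb C^*$-equivariant family over a line of positive weight, with projective fixed locus and all limits at $0$ existing, restriction to any fibre is an isomorphism on cohomology [HR, §1.3]. The fibre over $\gamma$ is $\Sigma_\gamma$, and there the tautological line bundles are the eigenline bundles. Their Chern classes generate the cohomology ring and are permuted by $\Gamma$. This determines the action. $\square$

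**Lemma 7.** *$\Phi$ has no odd cohomology.*

*Proof.* Let $\mathcal Y$ consist of the pairs $(\bar\sigma,F_\bullet)$ with $\bar\sigma\in\mathrm{Hom}(E,E/D)$, $F_l=D$, and $\bar\sigma F_i\subseteq F_{h(i)}/D$ for all $i$. It is a vector bundle over the variety of flags through $D$, so it is smooth. The projection $\mathcal Y\to\mathrm{Hom}(E,E/D)$ is projective and $P$-equivariant, with fibre $\Phi$ over $\bar\nu$.

Let $T'=(\mathbb C^*)^l\times\mathbb C^*$. The first factor acts by scaling the Jordan blocks of $\nu$, and the second acts by (7). Choose a $T'$-stable complement $N$ to the tangent space of the orbit $P\bar\nu$ at $\bar\nu$.

All operators of degree at most $0$ lie in $\mathrm{Lie}\,P$. So by (6), the normal space to the orbit is spanned by commutators $[u,\nu]$ with $u$ of positive degree. These have degree at least $2$, hence negative weight. Thus (7) contracts $\bar\nu+N$ to $\bar\nu$ as $c\to\infty$.

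The slice $\bar\nu+N$ is transverse to the $P$-orbit at $\bar\nu$. By contraction it is transverse to $P$-orbits everywhere. Its preimage $\mathcal Y_N$ is therefore smooth, and contraction gives $H^*(\mathcal Y_N)=H^*(\Phi)$.

The weights of $T'$ on $E$ are distinct. So a general contracting one-parameter subgroup of $T'$ has finitely many fixed points on $\mathcal Y_N$. The Białynicki-Birula decomposition paves $\mathcal Y_N$ by affine spaces, and Poincaré duality finishes the proof. $\square$

*Proof of Proposition 5.* The Leray spectral sequence for the right side of (5) starts with
$$H^*(BQ)\otimes A_\kappa\otimes H_*(\Phi).$$
All terms have even degree, so it degenerates. Thus $H_*^T(Y_\kappa)$ is even, and it has a $\Gamma$-stable filtration by $A$-submodules whose quotients are sums of shifted copies of $A_\kappa$. The filtration is finite in each degree. By Proposition 4, $H_*^T(Y_\kappa)$ satisfies (L).

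By evenness, the long exact sequences of the stratification break into short exact sequences. So $H_*^T(U_{h,l})$ satisfies (L). Since $U_{h,l}$ is smooth, this module is $H_T^*(U_{h,l})$ up to a shift. $\square$

## 5. The Hessenberg filtration splits

The next proposition shows in particular that Conjectures A and A′ are equivalent.

**Proposition 8.** *For every $k\ge1$, the $A\rtimes S_n$-module $H_*^T(U_k)$ is a direct sum of shifted modules $H_T^*(U_{h,l})$. Every pair $(h,l)$ occurs.*

*Proof.* **The strata.** The $GL_n(\mathbb C[[z]])$-orbits of lattice chains with $L_0\subseteq\mathbb C[[z]]^n$ are indexed by positive integers $u_1<\dots<u_n$ that are distinct modulo $n$. A representative is
$$L^u_j=\bigoplus_a z^{\lceil (j+u_a)/n\rceil-1}\,\mathbb C[[z]]\,e_a .$$
The operator $z^mE_{ba}$ preserves this chain if and only if $u_b\le u_a+mn$. So $gL^u\mapsto g(0)F^{\rm std}_\bullet$ is a well-defined map from the orbit to $\mathrm{Fl}(\mathbb C^n)$. Put
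$$h(a)=\max\{b:u_b\le u_a+kn\},\qquad l=\#\{a:u_a\le n\}.\tag{8}$$
Then $l\le h(1)$, and $\bar L_0=F_l$ on this orbit.

By [GKM], the intersection of the orbit with $Z_k$ is an iterated affine-space bundle over $\mathrm{Hess}_h$ under this map. Its intersection $C_u$ with $U_k$ is empty if $l=0$. Otherwise we obtain an iterated affine-space bundle $\pi:C_u\to U_{h,l}$.

Fix the colength of $L_0$. Then finitely many $u$ occur, and we order them so that the initial unions $U_{\le u}$ of strata are closed in $U_k$.

**The splitting.** We use closures of graphs, as in Karpenko's decomposition of relative cellular spaces [Ka]. Let $G_u$ be the closure of the graph of $\pi$ in $U_{\le u}\times\mathrm{Hess}_h$. The first projection $p_1$ is proper.

The closed condition $\bar L_0\subseteq F_l$ holds on the graph, hence on $G_u$. Since $\bar L_0$ lies in no coordinate hyperplane, neither does $F_l$. So the second projection $p_2$ maps *all* of $G_u$ into the open set $U_{h,l}$. We can therefore define
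$$\theta_u:H_T^*(U_{h,l})\to H_*^T(U_{\le u}),\qquad \theta_u(\eta)=p_{1*}\big(p_2^*\eta\cap[G_u]\big).$$
This map is $A$-linear. It commutes with monodromy, because the construction works in families after shrinking $\Omega$.

Over the open subset $C_u\subseteq U_{\le u}$, the variety $G_u$ is the graph itself. So $\theta_u$ followed by restriction to $C_u$ is the isomorphism $\eta\mapsto\pi^*\eta\cap[C_u]$. The localization sequence is therefore split short exact, and
$$H_*^T(U_{\le u})\cong H_*^T(U_{<u})\oplus H_T^*(U_{h,l}).$$
Induction gives the decomposition.

**Every pair occurs.** Given $(h,l)$, choose real numbers $r_1<\dots<r_n$ with
$$r_b<r_a+k\ \text{ if } b\le h(a),\qquad r_b>r_a+k\ \text{ if } b>h(a).$$
They can be chosen successively. Let $a$ be least with $h(a)\ge b$. If $a=b$, there is no upper constraint on $r_b$. Otherwise the upper bound $r_a+k$ exceeds both lower bounds, which are $r_{b-1}$ and (when $a>1$) $r_{a-1}+k$.

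Since $l\le h(1)$, we have $r_l<r_1+k$. Apply an increasing homeomorphism of $\mathbb R$ that commutes with translation by $k$ and makes $r_l-r_1<1$. Translate so that exactly $r_1,\dots,r_l$ lie in $(0,1)$. Perturb so that the fractional parts are distinct and nonzero.

Let $m_a\in[n]$ be the rank of the fractional part of $r_a$. Then $u_a=n\lfloor r_a\rfloor+m_a$ gives $(h,l)$ in (8). $\square$

Propositions 5 and 8, together with (2), give
$$\mathrm{Tor}_i^R(M_k,\mathbb C)_\lambda=0\qquad\text{for all }k\ge1\text{ and } i<\iota(\lambda).\tag{9}$$

## 6. Passage to the Hilbert scheme

Let $J\subset R$ be the ideal generated by the alternating polynomials, and put $I_{ij}=(x_i-x_j,\,y_i-y_j)$. The scheme $H$ is smooth of dimension $2n$ and projective over $\mathbb C^{2n}/S_n$. We use these results of Haiman [H1].

**(H1)** $J^k=\bigcap_{i<j}I_{ij}^k$.

**(H2)** The isospectral Hilbert scheme $\widetilde H\subset H\times\mathbb C^{2n}$ is the blow-up of $J$. It is Cohen–Macaulay, and finite and flat over $H$. The bundle $\mathcal P$ is the pushforward of $\mathcal O_{\widetilde H}$. It is a quotient of $\mathcal B^{\otimes n}$, where $\mathcal B$ is the tautological bundle with fibres $\mathbb C[x,y]/I$.

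**(H3)** The sign component of $\mathcal P$ is the ample line bundle $\mathcal O(1)$, and its pullback to $\widetilde H$ is $J\mathcal O_{\widetilde H}$. Multiplication followed by projection onto the sign component is a perfect pairing. So, compatibly with $R\rtimes S_n$,
$$\mathcal P^\vee\cong\mathcal P(-1)\otimes\mathrm{sgn}.$$

Versions of the next statement appear in [Ki, BL]. We prove the exact form that we need.

**Proposition 9.** *For all $k\ge1$,*
$$\Delta^kM_k=N_k:=\{\phi\in R\rtimes S_n:\phi(R)\subseteq J^k\}.$$
*For $k\gg0$, we have $M_k\cong H^0(H,\mathcal P\otimes\mathcal P^\vee(k))$, with $R\rtimes S_n$ acting on the first factor.*

*Proof.* **Localizing $\mathcal N$.** Fix $i<j$, and write $\alpha=x_i-x_j$, $\tau=(ij)$, $\partial=\partial_{ij}$ and $I=I_{ij}$. Put
$$\mathcal D=A_{(\alpha)}\big[y^{\pm1},(y_i-y_j)/\alpha\big],\qquad \mathcal N^\alpha=\sum_{w\in S_n}(\mathcal D+\mathcal D\partial)w .$$
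Explicitly, $\sum\psi_ww\in\mathcal N^\alpha$ if and only if $\alpha\psi_w\in\mathcal D$ and $\psi_w+\psi_{\tau w}\in\mathcal D$ for all $w$.

We claim that $A_{(\alpha)}\mathcal N=\mathcal N^\alpha$. The inclusion $\supseteq$ follows from $(y_i-y_j)/\alpha=[\partial,y_i]\tau$.

For the other inclusion, it suffices to show that $\bigcap_\beta\mathcal N^\beta$, which contains $1$, is stable under left multiplication by the generators of $\mathcal N$. This is clear for $A$, $y^{\pm1}$ and $S_n$. Let $\psi$ lie in the intersection. For $\beta\ne\alpha$ we have $\partial\psi\in\mathcal N^\beta$, since $\alpha$ is a unit in $A_{(\beta)}$. We also have $\partial\psi\in\mathcal N^\alpha$, because
$$\partial f=\partial(f)+\tau(f)\partial,\qquad \partial(\mathcal D)\subseteq\mathcal D,\qquad\partial^2=0.$$
This proves the claim.

A free $A$-module is the intersection of its localizations at height-one primes. Also $R\cap\alpha^m\mathcal D=I^m$, since the order of vanishing along $V(I)$ is nonnegative on $\mathcal D$. So by (CM1), an element $\phi=\sum\phi_ww\in R\rtimes S_n$ lies in $\Delta^kM_k$ if and only if, for all $i<j$ and all $w$,
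$$\phi_w\in I^{k-1},\qquad\phi_w+\phi_{\tau w}\in I^k.\tag{10}$$

**Comparison with $N_k$.** Condition (10) implies $\phi(R)\subseteq I^k$, because $\tau g-g\in I$ for all $g\in R$.

Conversely, suppose $\phi(R)\subseteq I^k$. Let $\mathfrak m$ be the ideal of a general point of $V(I)$. The stabilizer of this point is $\langle\tau\rangle$. Given $g\in R$ and $w\in S_n$, the Chinese remainder theorem gives $f\in R$ with $wf\equiv g$ and $w'f\equiv0$ modulo $\mathfrak m^k$ for all $w'\notin\{w,\tau w\}$. Hence
$$\phi_wg+\phi_{\tau w}\,\tau g\in\mathfrak m^k.$$
Taking $g=1$ and $g=\alpha$ gives (10). By (H1), $\Delta^kM_k=N_k$.

**Global sections.** Multiplication by $\Delta^{-k}$ embeds $\mathcal P(k)$ equivariantly in the constant sheaf $\mathrm{Frac}\,R$. For $k\gg0$ its space of sections is $\Delta^{-k}J^k$, by (H2) and (H3).

By Galois theory, a map $\mathcal P\to\mathcal P(k)$ is generically an element $\psi\in(\mathrm{Frac}\,R)\rtimes S_n$. Since $R$ generates $\mathcal P$, such a $\psi$ defines a map of sheaves if and only if $\Delta^k\psi(R)\subseteq J^k$.

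In that case $\Delta^k\psi$ preserves $R$, so its coefficients are regular wherever $S_n$ acts freely on $\mathbb C^{2n}$. The complement of that locus has codimension two. Hence $\Delta^k\psi\in R\rtimes S_n$, and $\mathrm{Hom}(\mathcal P,\mathcal P(k))=\Delta^{-k}N_k$. $\square$

By Serre vanishing, for $k\gg0$ we obtain
$$\mathrm{Tor}_i^R(M_k,\mathbb C)_\lambda\cong H^0\big(H,\ \mathcal H_i(\mathcal K_\lambda)\otimes\mathcal P^\vee(k)\big).\tag{11}$$
The sheaves on the right are globally generated for $k\gg0$. So (9) implies
$$\mathcal H_i(\mathcal K_\lambda)=0\qquad\text{for }i<\iota(\lambda).\tag{12}$$

## 7. Duality and the upper bound

**Lemma 10.** *The homology of $\mathcal K_\lambda$ is supported in dimension at most $n-d(\lambda)$.*

*Proof.* Describe $H$ as the quotient, by the free action of $GL_n$, of the triples $(a,b,v)$ consisting of two commuting matrices and a cyclic vector. We count dimensions as in [Ba].

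For a fixed nilpotent Jordan type with $r$ blocks, the commuting pairs with $a$ of that type form a variety of dimension $n^2$. The reductive quotient of the centralizer of $a$ has rank $r$. So requiring $b$ to be nilpotent lowers the dimension by $r$. This gives two bounds in $H$.

1. The locus where $a$ is nilpotent has dimension at most $n$.
2. The locus where $a$ and $b$ are nilpotent and $a$ has at least $d$ blocks has dimension at most $n-d$.

The homology of $\mathcal K$ is killed by all $x_i$ and $y_i$, so it is supported where $a$ and $b$ are nilpotent. By the second bound, it suffices to show that $\mathcal K_\lambda$ is exact near any such point at which $a$ has $r<d(\lambda)$ blocks.

By the first bound and (H2), $x_1,\dots,x_n$ is a regular sequence on $\mathcal P$. Hence $\mathcal K$ is quasi-isomorphic to a complex with terms $(\mathcal P/(x)\mathcal P)\otimes\Lambda^j\mathbb C^n$.

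Near our point, $\mathcal B/x\mathcal B$ has $r$ generators. So $\mathcal P/(x)\mathcal P$ is locally an $S_n$-equivariant quotient of $\mathcal O_H\otimes(\mathbb C^r)^{\otimes n}$. Now
$$(\mathbb C^r)^{\otimes n}\otimes\Lambda^j\mathbb C^n=\mathrm{Ind}_{S_{n-j}\times S_j}^{S_n}\Big((\mathbb C^r)^{\otimes(n-j)}\boxtimes\big((\mathbb C^r)^{\otimes j}\otimes\mathrm{sgn}\big)\Big).$$
The first factor contains only shapes with at most $r$ rows, and the second only shapes with at most $r$ columns. By the Littlewood–Richardson rule, every constituent $S^\mu$ has $\mu_{r+1}\le r$, that is, $d(\mu)\le r$. So $S^\lambda$ does not occur. $\square$

*Proof of Theorem 2.* The group $S_n$ acts trivially on the top exterior power of the span of all the $x_i$ and $y_i$. Koszul self-duality and (H3) therefore give
$$(\mathcal K_{\lambda'})^\vee\cong\mathcal K_\lambda(-1)[-2n].$$
These are bounded complexes of vector bundles, so there is a spectral sequence
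$$\mathcal Ext^p\big(\mathcal H_j(\mathcal K_{\lambda'}),\mathcal O_H\big)\ \Longrightarrow\ \mathcal H_{2n-p-j}(\mathcal K_\lambda)(-1).\tag{13}$$

A nonzero term has $j\ge\iota(\lambda')$, by (12). It also has $p\ge n+d(\lambda)$, by Lemma 10 and the smoothness of $H$. Hence $\mathcal H_i(\mathcal K_\lambda)\ne0$ forces
$$i\le n-d(\lambda)-\iota(\lambda')=\iota(\lambda).$$
Together with (12), this shows that the homology is concentrated in degree $\iota(\lambda)$.

Now (13) shows that $\mathcal Ext^p(\mathcal F_{\lambda'},\mathcal O_H)$ vanishes for $p\ne n+d(\lambda)$, and equals $\mathcal F_\lambda(-1)$ for $p=n+d(\lambda)$. These sheaves are nonzero, because the derived McKay functor is an equivalence [H2]. So they are Cohen–Macaulay of dimension $n-d(\lambda)$. $\square$

*Proof of Theorem 1.* Theorem 2 and (11) prove the statement for $M_k$ when $k\gg0$. By (2), it holds for $H_*^T(U_k)$ for such $k$.

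By Proposition 8, every $H_T^*(U_{h,l})$ is a direct summand of this module. So the statement holds for every $(h,l)$. Applying Proposition 8 and (2) again proves it for $M_k$ for all $k\ge1$. $\square$

## 8. Unimodality

*Proof of Theorem 3.* Let $GL_2$ act on $R$ through each pair $(x_i,y_i)$. This action commutes with $S_n$ and preserves $J$. Hence $GL_2$ acts coefficientwise on $N_k=\Delta^kM_k$. It commutes with the dot and star actions transported from $M_k$, and its diagonal torus gives the bigrading of $N_k$.

The Koszul differential is $GL_2$-equivariant, and $N_k$ is finitely generated over $R$. So each $\mathrm{Tor}_i^R(N_k,\mathbb C)$ is a finite-dimensional polynomial representation of $GL_2\times S_n\times S_n$.

Taking the Euler characteristic of the Koszul complex substitutes $Y(1-q)(1-t)$ for $Y$. By (CM2) and the dual Cauchy identity,
$$\sum_i(-1)^i\,\mathrm{Frob}\,\mathrm{Tor}_i^R(N_k,\mathbb C)=\omega_X\nabla_X^k\,e_n[XY]=\sum_\lambda(\omega\nabla^ks_{\lambda'})[X]\;s_\lambda[Y].$$
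By Theorem 1, only $i=\iota(\lambda)$ contributes to the coefficient of $s_\lambda[Y]$. This proves the character formula.

The irreducible polynomial characters of $GL_2$ are $(qt)^a(q^b+\dots+t^b)$. Those of a given total degree are symmetric and unimodal about a common centre. At $t=q^{-1}$ they become $q^b+q^{b-2}+\dots+q^{-b}$. Both unimodality statements follow. $\square$
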